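\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\V}{\mathbf V}
\newcommand{\Sp}{\textup{Sp}}
\newcommand{\Emb}{\textup{Emb}}
\newcommand{\Cone}{\textup{Cone}}
\newcommand{\id}{\textup{id}}
\newcommand{\MT}{\textup{MTSO}(2)}
\newcommand{\To}{\longrightarrow}
\newcommand{\cw}{\curlywedge}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\coker}{coker}
\title{Integral representation stability for the homology of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show for every $k$ that $H_k(\I_{g,1};\Z)$ is generated, already as an abelian group, by classes coming from the standard subsurfaces of genus $\frac72k(k+5)+6$. For large $g$ the stabilization map is injective, and the $k$th Betti number over any field is a polynomial in $g$ of degree $3k$. Along the way we prove an equivariant connectivity theorem for complexes of tethered handles with restricted homology classes. Over $\Q$, genus $4k+4$ suffices to generate under $\Sp(2g,\Z)$. For $k=2$ and $g\ge12$, genus $4$ suffices and genus $3$ does not.
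\end{abstract}
\tableofcontents

\section{Introduction}
Let $F_g=F_{g,1}$ be a compact oriented surface of genus $g$ with one boundary component, and $\G_g$ its mapping class group. Write $L_g=H_1(F_g;\Z)$, equipped with the intersection form, and $G_g=\Sp(2g,\Z)$. The Torelli group $\I_g=\I_{g,1}$ sits in the exact sequence
\[
1\To \I_g\To\G_g\To G_g\To 1 ,
\]
which makes its homology a $G_g$-module.

Number the handles of $F_g$ by $[g]=\{1,\dots,g\}$. An increasing injection $f:[m]\to[g]$ selects a subsurface and gives a homomorphism $f_*:\G_m\to\G_g$ carrying $\I_m$ into $\I_g$; see Section \ref{ss:handles}. For given $m$ and $g$ these homomorphisms are all conjugate. The inclusion $[g]\subset[g+1]$ gives the stabilization map.

Boldsen and Dollerup \cite{BD} proved that for $g\ge7$ the image of $H_2(\I_6;\Q)$ generates $H_2(\I_g;\Q)$ as a $G_g$-module. Our main theorem treats all degrees and all coefficients, and it needs only finitely many translates of the image. Put
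\[
d_k=\tfrac72\,k(k+5)+6 .
\]

\begin{thm}\label{t:main}
Let $k\ge0$ and let $R$ be an abelian group.
\begin{itemize}
\item[$(i)$] For $g\ge d_k$, the group $H_k(\I_g;R)$ is the sum of the images of the maps
\[ f_*:H_k(\I_{d_k};R)\To H_k(\I_g;R),\qquad f:[d_k]\to[g]\text{ increasing}. \]
In particular, for $g>d_k$ the image of $H_k(\I_{g-1};R)$ generates $H_k(\I_g;R)$ as an $\Sp(2g,\Z)$-module.
\item[$(ii)$] For $g\ge d_{k+1}-1$, the map $H_k(\I_g;R)\to H_k(\I_{g+1};R)$ is injective.
\item[$(iii)$] If $R$ is a field, then for $g\ge d_{k+1}-1$ the dimension of $H_k(\I_g;R)$ is a polynomial in $g$ of degree exactly $3k$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:FI}
The groups $H_k(\I_g;\Z)$, $g\ge k+2$, form a finitely generated FI-module. There is a positive integer, depending only on $k$, that annihilates the torsion of all of them.
\end{cor}

The strongest earlier result in all degrees is due to Gaifullin \cite{Gai}. It gives representation stability with rational coefficients, with generation from genus $6k+1$. We improve that range too, and we find the optimal genus in the theorem of Boldsen and Dollerup when $g\ge12$.

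\begin{thm}\label{t:rational}\quad
\begin{itemize}
\item[$(i)$] For $g\ge4k+4$, the image of $H_k(\I_{4k+4};\Q)$ generates $H_k(\I_g;\Q)$ as a $G_g$-module.
\item[$(ii)$] For $g\ge12$, the image of $H_2(\I_4;\Q)$ generates $H_2(\I_g;\Q)$ as a $G_g$-module, and the image of $H_2(\I_3;\Q)$ does not.
\end{itemize}
\end{thm}

Theorem \ref{t:rational} is a short deduction from known results and is proved in Section \ref{s:rational}. The rest of the paper concerns Theorem \ref{t:main}. It depends on the following theorem from Gaifullin's preprint.

\begin{thm}[\cite{Gai}]\label{t:Gai}
For $g\ge k+2$, the abelian group $H_k(\I_g;\Z)$ is finitely generated, and $(t-1)^{k+1}$ annihilates it for every transvection $t\in G_g$.
\end{thm}

We study the homology of $\I_n$ through its action on complexes of tethered handles. For a subgroup $U\subseteq L_n$, let $W(U)$ be the semi-simplicial set of tuples of disjoint tethered handles in $F_n$ whose homology lies in $U$. The \emph{Witt index} $w(U)$ is the largest $p$ for which there is a form-preserving map $L_p\to U$. In Section \ref{s:conn} we prove:

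\begin{thm}\label{t:conn}
If $w(U)>7k$, then $H_k\big(B\I_n,\;E\I_n\times_{\I_n}|W(U)|;\Z\big)=0$.
\end{thm}

The point is that the range does not depend on the corank of $U$. We apply this to the iterated differences of the Torelli chains, which we now define.

Let $E\G_n$ be the contractible simplicial set with $q$-simplices $\G_n^{q+1}$. Let $T_n=C_*(E\G_n)_{\I_n}$ be its normalized chain complex modulo left translation by $\I_n$. This is a complex of free $\Z[G_n]$-modules with homology $H_*(\I_n;\Z)$. The subsets $S\subseteq[j]$ index a commutative cube $S\mapsto T_{n+|S|}$, in which $S\subseteq S'$ acts through the increasing map $[n]\sqcup S\to[n]\sqcup S'$. Let $D^j_n$ be the total complex of this cube, with the vertex $S$ shifted up by $j-|S|$. It is a complex of $G_n$-modules, and it is functorial for increasing injections $[n]\to[n']$. If $\iota$ denotes the map induced by $[n]\subset[n+1]$, then
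\begin{equation}\label{e:cone}
D^0_n=T_n,\qquad D^{j+1}_n=\Cone\big(\iota:D^j_n\to D^j_{n+1}\big).
\end{equation}
Put $N_k=d_k-6k$, so that $N_0=6$ and $N_k=N_{k-1}+7k+8$. In Section \ref{s:vanish} we prove:

\begin{thm}\label{t:vanish}
If $j>3k$ and $n\ge N_k$, then $H_k(D^j_n)=0$.
\end{thm}

Granting this, we can prove the main theorem.

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $h^j_k(n)=H_k(D^j_n\otimes R)$. By Theorem \ref{t:vanish} and universal coefficients, $h^j_k(n)=0$ for $j>3k$ and $n\ge N_k$. Say that a functor $h$ on increasing injections is \emph{generated in degrees $\le a$} if for $n>a$ the group $h(n)$ is the sum of the images of $h(n-1)$. Let $\kappa^j_k(n)$ and $c^j_k(n)$ be the kernel and cokernel of $\iota:h^j_k(n)\to h^j_k(n+1)$. From \eqref{e:cone} we get exact sequences of functors
\begin{equation}\label{e:ses}
0\To c^j_k\To h^{j+1}_k\To\kappa^j_{k-1}\To0 .
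\end{equation}
By property $(b)$ of Section \ref{ss:handles}, any increasing $[n]\to[n+1]$ acts on $D^j_n$ as $\iota$ followed by an automorphism of $D^j_{n+1}$. So it acts as zero on $\kappa^j_{k-1}(n)$.

Suppose $h^{j+1}_k$ is generated in degrees $\le a$. Then so is its quotient $\kappa^j_{k-1}$, and hence
\begin{equation}\label{e:kappa}
\kappa^j_{k-1}(n)=0\quad\text{for }n>a .
\end{equation}
Thus $c^j_k$ agrees with $h^{j+1}_k$ in degrees $>a$, and is generated in degrees $\le a+1$. For $n\ge a+2$ it follows that $h^j_k(n+1)$ is spanned by $\iota\, h^j_k(n)$ and the other images of $h^j_k(n)$. So $h^j_k$ is generated in degrees $\le a+2$.

Since $c^{3k}_k(n)\subseteq h^{3k+1}_k(n)=0$ for $n\ge N_k$, the functor $h^{3k}_k$ is generated in degrees $\le N_k$. By descending induction, $h^j_k$ is generated in degrees $\le d_k-2j$ for $0\le j\le3k$. The case $j=0$ is $(i)$.

For every $j\ge0$ we now know that $h^{j+1}_{k+1}$ is generated in degrees $\le d_{k+1}-2$. By \eqref{e:kappa}, $\kappa^j_k(n)=0$ for $n\ge d_{k+1}-1$. The case $j=0$ is $(ii)$.

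In this range $\kappa^j_{k-1}(n)$ vanishes as well, so for all $j$ there are exact sequences
\[0\To h^j_k(n)\To h^j_k(n+1)\To h^{j+1}_k(n)\To0 .\]
Let $R$ be a field. The dimensions are finite by Theorem \ref{t:Gai}. The $(3k+1)$st finite difference of $\dim h^0_k(n)$ therefore vanishes, and this function is a polynomial of degree $\le3k$.

For the lower bound we use the Johnson homomorphism $\tau:\I_g\to\Lambda^3L_g$, which is onto \cite{J2}. Let $a_i,b_i$ be the symplectic basis of the $i$th handle, and choose $\varphi\in\I_3$ with $\tau(\varphi)=a_1\wedge a_2\wedge a_3$. Each increasing $f:[3k]\to[g]$ gives $k$ commuting copies of $\varphi$, and so an abelian cycle. Under $\tau$, different $f$ give different basis vectors of $H_k(\Lambda^3L_g;R)=\Lambda^k(\Lambda^3L_g)\otimes R$. Hence $\dim H_k(\I_g;R)\ge\binom g{3k}$, which proves $(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:FI}]
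The permutation matrices in $G_g$ make $g\mapsto H_k(\I_g;\Z)$ an FI-module in which increasing maps act by $f_*$. Its part in degrees $\ge k+2$ is finitely generated by Theorems \ref{t:main}$(i)$ and \ref{t:Gai}. Submodules of finitely generated FI-modules over $\Z$ are finitely generated \cite{CEFN}. Apply this to the submodule of elements of finite order.
\end{proof}

We do not expect $d_k$ to be close to optimal. For example $d_2=55$, so for generation under $G_g$ in degree two the earlier ranges are better. The quadratic growth comes only from the recursion in Section \ref{ss:induction}. We have not been able to obtain a linear range over $\Z$.

\vspace{0.3cm}
We end the introduction with the history of the problem and the origin of the methods. Church and Farb \cite{CF} conjectured representation stability for $H_k(\I_g;\Q)$. After \cite{BD}, Miller, Patzt and Wilson \cite{MPW} proved central stability for $H_2(\I_g;\Z)$ (see also \cite{Bah}), and Kassabov and Putman \cite{KP} proved that this group is a finitely generated $G_g$-module. Minahan and Putman \cite{MP} settled the rational conjecture for $k=2$, and Gaifullin \cite{Gai} for all $k$. Both build on the calculations of Kupers and Randal-Williams \cite{KRW}. To our knowledge, no integral generation theorem was known for $k\ge3$, and all three parts of Theorem \ref{t:main} are new for $k\ge2$ with $\Z$ or $\F_p$ coefficients.

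Complexes like $W(U)$ were introduced by Putman \cite{P1}, whose connectivity range depends on the corank of $U$. The idea of building the symplectic groups from the mapping class groups by attaching cells, used in Section \ref{ss:cells}, is taken from Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. The descending induction above is a version of the bounds for FI-complexes in \cite{CMNR} and \cite{GL}, arranged so that no symmetric group action on chains is needed. The new step is in Section \ref{s:vanish}. There we use self-duality of the simple modules of $\Sp(2n,\F_\ell)$ to transfer a vanishing theorem from the partial Torelli groups to the Torelli group itself.

\section{Connectivity of complexes of tethered handles}\label{s:conn}

\subsection{Handles and lattices}\label{ss:handles}
Realize $F_n$ as the rectangle $[0,n]\times[0,1]$ with one handle attached in each unit square. Placing surfaces side by side gives a strictly associative product $\oplus:\G_a\times\G_b\to\G_{a+b}$. Join each handle to the top edge by a vertical arc. For an increasing injection $f:[m]\to[n]$, a regular neighbourhood of the top edge, the handles $f(1),\dots,f(m)$ and their arcs is a copy of $F_m$. Extension by the identity defines $f_*:\G_m\to\G_n$. These maps are functorial, cover the evident inclusions of symplectic groups, and have two further properties.
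\begin{itemize}
\item[$(a)$] $(f\sqcup f')_*(\gamma\oplus\gamma')=f_*\gamma\oplus f'_*\gamma'$.
\item[$(b)$] Given $f,f':[m]\to[n]$, there is $\beta\in\G_n$ such that, for every $s\ge0$, the map $(f'\sqcup\id_{[s]})_*$ is $(f\sqcup\id_{[s]})_*$ followed by conjugation by $\beta\oplus1$.
\end{itemize}
To obtain $\beta$, slide the chosen handles horizontally to their new places and let the other handles pass beneath them. It acts on $L_n$ by permuting the handles.

A \emph{tethered handle} is an embedded, parametrized copy of $F_1$ together with an arc joining it to the top left corner of $F_n$. Let $W_n^p$ be the set of isotopy classes of $p$-tuples of tethered handles that are disjoint away from the corner, listed in the order in which the arcs leave it. The face $\partial_i$ forgets the $i$th handle. This is an augmented semi-simplicial set whose $(p-1)$-simplices are $W^p_n$. The group $\G_n$ is transitive on $W^p_n$, and the stabilizer of the first $p$ standard handles is $1\oplus\G_{n-p}$.

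For a finitely generated free abelian group $U$ with an alternating form, let $\Emb(L_p,U)$ be the set of form-preserving maps $L_p\to U$. The face $\partial_i$ omits the $i$th hyperbolic pair. Taking homology gives maps $W_n^p\to\Emb(L_p,L_n)$ compatible with the faces. In both augmented chain complexes we place the $p$-tuples in degree $p$.

\begin{thm}\label{t:known}\quad
\begin{itemize}
\item[$(i)$] $H_p(\Z[W_n^\bullet])=0$ for $n>2p$.
\item[$(ii)$] $H_p(\Z[\Emb(L_\bullet,U)])=0$ for $w(U)>2p+1$.
\end{itemize}
\end{thm}

Part $(i)$ expresses that the complex of tethered handles is $\frac{n-3}2$-connected. This is due to Hatcher and Vogtmann \cite{HV}; see also \cite[Theorem 6.25]{PS} and \cite[\S5.6]{RWW}. For $(ii)$, the unordered complex is weakly Cohen--Macaulay of dimension $\lfloor\frac{w(U)-2}2\rfloor$ by \cite[Theorem 3.2]{GRW1}, with form parameter $(-1,\Z)$. The ordered complex is then $\lfloor\frac{w(U)-4}2\rfloor$-connected by \cite[Proposition 2.14]{RWW}.

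By a \emph{lattice of genus $n$} we mean a group with a form that is isomorphic to $L_n$.

\begin{lem}\label{l:witt}
Let $V=V'\perp V''$ be an orthogonal sum of lattices, with $V''$ of genus $e$. Then $w(U\cap V')\ge w(U)-2e$ for every subgroup $U\subseteq V$.
\end{lem}
\begin{proof}
By the normal form for integral alternating forms, $2w(U)$ is the minimum over primes $\ell$ of the rank of the form on $U/\ell U$. The group $U\cap V'$ is the kernel of the projection $U\to V''$, so it is a summand of $U$ of corank $\le2e$. Restricting to it lowers each of these ranks by at most $4e$.
\end{proof}

\subsection{Modules over the Torelli chains}
A \emph{sequence} $X$ consists of a complex $X_n$ of $G_n$-modules for each $n\ge0$. We require these complexes to lie in non-negative degrees and to be degreewise free as abelian groups. For a lattice $V$ of genus $n$, put $X(V)=\Z[\textup{Iso}(L_n,V)]\otimes_{\Z[G_n]}X_n$. Sequences have the tensor product
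\[(X\otimes Y)(V)=\bigoplus_{V=V'\perp V''}X(V')\otimes Y(V''),\]
which preserves quasi-isomorphisms in each variable. A map $X\otimes Y\to Z$ is the same as a family of $G_a\times G_b$-equivariant maps $X_a\otimes Y_b\to Z_{a+b}$.

The shuffle product and $\oplus$ make $T=(T_n)$ an associative algebra with unit $T_0=\Z$. A \emph{module} will mean a left $T$-module. The sequence $A=H_0(T)$, with $A_n=\Z$, is a module through the augmentation $T\to A$.

If $X$ is a module and $V'\subseteq V$ are lattices, multiplication by $1\in A(V'^\perp)$ gives a map $H_qX(V')\to H_qX(V)$. Its image is fixed by $\Sp(V'^\perp)$. We say that $H_qX$ is \emph{generated in genus $\le e$} if every $H_qX(V)$ is spanned by these images with $V'$ of genus $\le e$.

The shift $\Sigma^mX$, defined by $\Sigma^mX(V)=X(V\perp L_m)$, is again a module. By property $(a)$, the maps in the cube $S\mapsto\Sigma^{|S|}T$ are module maps. Hence $D^j=(D^j_n)$ is a module.

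\begin{lem}\label{l:K}
To a module $X$, a lattice $V$ and a subgroup $U\subseteq V$ one can assign a chain complex $K_UX(V)$. It is functorial in $X$ and commutes with mapping cones and degree shifts. Writing $KX(V)=K_VX(V)$, the following hold.
\begin{itemize}
\item[$(i)$] There is a first quadrant spectral sequence
\[E^1_{p,q}=\bigoplus_{\s\in\Emb(L_p,U)}H_qX(\s^\perp)\ \Longrightarrow\ H_{p+q}K_UX(V).\]
Here $\s^\perp$ is the complement of the image of $\s$ in $V$, and $d^1$ is the alternating sum of the maps induced by $\s^\perp\subset(\partial_i\s)^\perp$.
\item[$(ii)$] $H_*K_UT(L_n)$ is the relative homology in Theorem \ref{t:conn}.
\item[$(iii)$] $H_kKT(V)=0$ if $V$ has genus $>2k$, and $H_kK_UA(V)=0$ if $w(U)>2k+1$.
\item[$(iv)$] For any sequence $Y$,
\[K_U(T\otimes Y)(V)=\bigoplus_{V=V'\perp V''}K_{U\cap V'}T(V')\otimes Y(V'').\]
\item[$(v)$] $K\Sigma^mX(V)$ is quasi-isomorphic to $K_VX(V\perp L_m)$.
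\end{itemize}
\end{lem}
\begin{proof}
Let $P_n$ be the total complex of $\big(\Z[W_n^\bullet]\otimes C_*(E\G_n)\big)_{\I_n}$. The inclusion $F_a\subset F_{a+b}$ gives maps $W^p_a\to W^p_{a+b}$. They commute with the faces, and their images are fixed by $1\oplus\G_b$. Together with the shuffle product they make $P$ a right $T$-module.

Sorting tuples by their homology splits $P(V)$, as a graded group, into summands $P^\s(V)$ indexed by $\s\in\Emb(L_p,V)$, $p\ge0$. The right action preserves the label $\s$, and $\partial_i$ changes it to $\partial_i\s$.

Form the two-sided bar complex $\bigoplus_{r\ge0}(P\otimes T^{\otimes r}\otimes X)(V)$. Let $B^\s$ be the part in which the first factor has label $\s$, and define $K_UX(V)$ to be the subcomplex $\bigoplus_{\textup{im}\,\s\subseteq U}B^\s$. It is functorial and commutes with cones and shifts, and $(iv)$ is immediate from the definition.

To prove $(i)$, filter by $p$. Since $\G_{n-p}\to G_{n-p}$ is onto, $\I_n$ is transitive on the tuples with a given label $\s$, and the stabilizer is conjugate to $\I_{n-p}$. In particular $P^\s(\textup{im}\,\s)$ is the chain complex of $E\G_p$; let $e_\s$ be a vertex in it. For each lattice $V_0\supseteq\textup{im}\,\s$, the map
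\[T(\s^\perp\cap V_0)\To P^\s(V_0),\qquad t\mapsto e_\s t,\]
is a quasi-isomorphism. Indeed, in coordinates it is $C_*(E\G_{n-p})_{\I_{n-p}}\to C_*(E\G_n)_{\I_{n-p}}$. So, up to the shift by $p$, the complex $B^\s$ is quasi-isomorphic to the bar resolution of $X(\s^\perp)$, and $x\mapsto e_\s\otimes x$ is a quasi-isomorphism $X(\s^\perp)\to B^\s$. This identifies $E^1$.

The complex $P^{\partial_i\s}(\textup{im}\,\s)$ has $H_0=\Z$. Hence $\partial_ie_\s$ is homologous to $e_{\partial_i\s}t$, where $t$ is a vertex in $T$ of the omitted handle. For a cycle $x$, the cycles $e_{\partial_i\s}t\otimes x$ and $e_{\partial_i\s}\otimes tx$ are homologous in the bar complex. This identifies $d^1$.

For $X=T$, the augmentation $B^\s\to P^\s(V)$ is a quasi-isomorphism for each $\s$. So $K_UT(V)\simeq\bigoplus_{\textup{im}\,\s\subseteq U}P^\s(V)$, which is $(ii)$. In particular $KT\simeq P$, and the first half of $(iii)$ follows from Theorem \ref{t:known}$(i)$. For $X=A$ the $E^1$ page is the single row $\Z[\Emb(L_\bullet,U)]$, so the second half follows from Theorem \ref{t:known}$(ii)$.

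Finally, $K\Sigma^mX(V)$ is the subcomplex of $K_VX(V\perp L_m)$ in which the lattice of the last factor contains $L_m$. The inclusion is an isomorphism on $E^1$, which gives $(v)$.
\end{proof}

\subsection{Attaching cells}\label{ss:cells}
Put $e_2=2$, and $e_d=2d+1$ for $d\ge3$. Then
\begin{equation}\label{e:slope}
e_d\le 2d+1\quad\text{and}\quad 2e_d\le7(d-1)\qquad\text{for all }d\ge2 .
\end{equation}
We write $Y[d]$ for a sequence of $G_n$-modules placed in homological degree $d$.

\begin{lem}\label{l:cells}
There are modules $X^2=\Cone(T\to A),\,X^3,\,X^4,\dots$ such that $H_qX^d=0$ for $q<d$ and
\[X^{d+1}=\Cone\big(T\otimes Y^d[d]\to X^d\big),\]
where each $Y^d_n$ is a free $\Z[G_n]$-module and $Y^d_n=0$ for $n>e_d$.
\end{lem}
\begin{proof}
We carry the following statement through the induction:
\begin{equation}\label{e:line}
H_qKX^d(V)=0\quad\text{whenever $V$ has genus }>2q+1 .
\end{equation}
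For $X^2$ it follows from Lemma \ref{l:K}$(iii)$. Also $H_0X^2=H_1X^2=0$ and $H_2X^2=H_1T$.

Suppose $X^d$ has been constructed. Its homology starts in degree $d$, so
\[H_dKX^d(V)=E^2_{0,d}=\coker\Big(\bigoplus_{\s\in\Emb(L_1,V)}H_dX^d(\s^\perp)\To H_dX^d(V)\Big).\]
By \eqref{e:line}, $H_dX^d$ is generated in genus $\le2d+1$. For $d=2$ it is generated in genus $\le2$. Indeed, by Johnson \cite{J1}, for $n\ge3$ the group $\I_n$ is generated by the $\G_n$-conjugates of a bounding pair map supported in $F_2$.

For $n\le e_d$, choose a free module $Y^d_n$ and a map from it to the $d$-cycles of $X^d_n$ that is onto homology. The resulting module map $T\otimes Y^d[d]\to X^d$ is onto in $H_d$. Its cone $X^{d+1}$ thus has no homology in degrees $\le d$.

By Lemma \ref{l:K}$(iii)$ and $(iv)$, the group $H_{q-1}K(T\otimes Y^d[d])(V)$ vanishes when the genus of $V$ exceeds $2(q-1-d)+e_d$. This number is at most $2q-1$. The long exact sequence of the cone now gives \eqref{e:line} for $X^{d+1}$.
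\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conn}]
By Lemma \ref{l:K}$(ii)$ we must show that $H_kK_UT(V)=0$ when $w(U)>7k$. We use induction on $k$, for all $U\subseteq V$ at once. For $k=0$ it holds because $\Emb(L_1,U)$ is nonempty.

Let $k\ge1$, and consider the exact sequence
\[H_{k+1}K_UX^2(V)\To H_kK_UT(V)\To H_kK_UA(V).\]
The right-hand group is zero since $w(U)>2k+1$. For $2\le d\le k+1$ we have
\[H_{k+1}K_U(T\otimes Y^d[d])(V)=\bigoplus_{V=V'\perp V''}H_{k+1-d}K_{U\cap V'}T(V')\otimes Y^d(V''),\]
and only $V''$ of genus $\le e_d$ contribute. For these, Lemma \ref{l:witt} and \eqref{e:slope} give
\[w(U\cap V')>7k-2e_d\ge7(k+1-d).\]
So the sum is zero by induction, and $H_{k+1}K_UX^d(V)\to H_{k+1}K_UX^{d+1}(V)$ is injective. Hence $H_{k+1}K_UX^2(V)$ embeds in $H_{k+1}K_UX^{k+2}(V)$. The latter vanishes by Lemma \ref{l:K}$(i)$, because $X^{k+2}$ has no homology in degrees $\le k+1$.
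\end{proof}

\begin{cor}\label{c:conn}
For all $i,j,q\ge0$ and $n>7q$ we have $H_qK\Sigma^iD^j(L_n)=0$.
\end{cor}
\begin{proof}
By Lemma \ref{l:K}$(v)$ and Theorem \ref{t:conn}, $H_qK\Sigma^mT(L_n)=0$ for $n>7q$ and every $m$. The module $\Sigma^iD^j$ is built from modules $\Sigma^mT$ by iterated mapping cones, which preserve this vanishing range.
\end{proof}

\section{Vanishing of the iterated differences}\label{s:vanish}
We prove Theorem \ref{t:vanish} by showing that the first possibly nonzero homology group of $D^j_n$ is generated by the invariants of a certain subgroup of $G_n$, and that it has no coinvariants for the same subgroup.

\subsection{Stable coinvariants}
For a module $X$, left multiplication by the identity vertex of $T_1$ induces maps $(X_n)_{G_n}\to(X_{n+1})_{G_{n+1}}$. The colimits below are taken along these maps.

\begin{prop}\label{p:stable}
If $i\ge0$ and $j>3k$, then $\colim_n H_k\big(((\Sigma^iD^j)_n)_{G_n}\big)=0$.
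\end{prop}
\begin{proof}
Let $\G_{n|r}\subseteq\G_{n+r}$ be the preimage of $G_n\times1$. This partial Torelli group is the stabilizer of the projection $L_{n+r}\to L_r$ onto the last $r$ handles. The complex $(T_{n+r})_{G_n}$ computes its homology. By the spectral sequence of a cube, it suffices to show for each $q\le k$ that the cube of abelian groups
\begin{equation}\label{e:cube}
S\longmapsto\colim_nH_q(\G_{n\,|\,i+|S|};\Z),\qquad S\subseteq[j],
\end{equation}
has acyclic total complex.

We use the theorem of Galatius and Randal-Williams \cite[Theorem 1.5]{GRW2} in dimension two, for the tangential structure $BSO(2)\times BL_r\to BO(2)$. Consider the moduli space of connected oriented surfaces bounding a circle, equipped with a $\pi_1$-surjective map to $BL_r$ that is constant on the boundary. Stabilize it infinitely often by handles that map to the base point. The theorem says that the Pontryagin--Thom map from the result to $\Omega^\infty(\MT\wedge(BL_r)_+)$ is a homology isomorphism.

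The identity component of the diffeomorphism group of such a surface is contractible, and so are the components of its space of structures. Hence the component of the moduli space containing $F_{n+r}$, with the projection $L_{n+r}\to L_r$, is $B\G_{n|r}$. Translating to the base component, we get
\begin{equation}\label{e:GRW}
\colim_nH_q(\G_{n|r})\cong H_q\big(\Omega_0^\infty(\MT\wedge(BL_r)_+)\big).
\end{equation}
For an increasing $f:[r]\to[r']$, the map $B\G_{n|r}\to B\G_{n|r'}$ composes the structure with $BL_r\to BL_{r'}$ and then glues on one fixed surface with a fixed structure. The Pontryagin--Thom map is natural for the first operation, and the second changes it by a translation. So \eqref{e:GRW} is natural in $f$.

The space $BL_r$ is a product of $2r$ circles. Stably, therefore, $(BL_r)_+\simeq\bigvee_JS^{|J|}$, where $J$ runs over the subsets of the standard basis of $L_r$. This splitting is compatible with coordinate inclusions. It gives
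\[\Omega_0^\infty(\MT\wedge(BL_r)_+)\simeq\prod_JY_J,\qquad Y_J=\Omega^\infty_0\big(S^{|J|}\wedge\MT\big),\]
and $f$ acts as the inclusion of a subproduct. The spectrum $\MT$ has no homotopy below degree $-2$. So $Y_J$ has no reduced homology below degree $\max(1,|J|-2)$, and this number is at least $|J|/3$. Now
\[H_q\Big(\prod_JY_J\Big)=\bigoplus_{\mathcal J}\widetilde H_q\Big(\bigwedge_{J\in\mathcal J}Y_J\Big),\]
where $\mathcal J$ runs over families of subsets, and this is natural for inclusions of subproducts. A summand can be nonzero only if $\sum_{J\in\mathcal J}|J|\le3q$. In that case $\mathcal J$ involves at most $3q$ handles.

Thus \eqref{e:cube} is a direct sum of cubes, one for each such $\mathcal J$. Since $j>3q$, some element of $[j]$ is not involved in $\mathcal J$. In that direction all maps of the corresponding cube are isomorphisms, so its total complex is acyclic.
\end{proof}

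\subsection{Invariants and coinvariants}

\begin{lem}\label{l:dual}
Let $n\ge2$. Let $M$ be a $G_n$-module that is finitely generated as an abelian group and on which transvections act unipotently. Let $Q\subseteq G_n$ be a subgroup. If $M^Q$ generates $M$ as a $G_n$-module and $M_Q=0$, then $M=0$.
\end{lem}
\begin{proof}
If $M\ne0$, it has a simple quotient $N$, which is a finite-dimensional $\F_\ell$-vector space for some prime $\ell$. The hypotheses give $N^Q\ne0$ and $N_Q=0$.

Let $t$ be the transvection along a primitive vector. It is unipotent on $N$, so $t^{\ell^s}$ acts trivially for some $s\ge1$. By Mennicke \cite{Men}, the normal closure of $t^{\ell^s}$ is the principal congruence subgroup of level $\ell^s$. So $N$ is a simple module for $\Sp(2n,\Z/\ell^s)$. The kernel of reduction modulo $\ell$ is a normal $\ell$-subgroup, and hence acts trivially. Thus $N$ is a module for $\Sp(2n,\F_\ell)$.

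By Steinberg \cite{St}, each simple module of this group over $\overline{\F}_\ell$ is the restriction of a simple module of the algebraic group. These are self-dual, since $-1$ lies in the Weyl group. The module $N\otimes\overline{\F}_\ell$ is semisimple, so it is self-dual as well. Therefore $\dim N_Q=\dim N^Q$, a contradiction.
\end{proof}

\subsection{The induction}\label{ss:induction}

\begin{proof}[Proof of Theorem \ref{t:vanish}]
We use induction on $k$. The case $k=0$ holds because $H_0T$ is constant. Let $k\ge1$ and $j>3k$, and write $M(n)=H_k(D^j_n)$. By induction,
\begin{equation}\label{e:IH}
H_q(D^j_n)=0\qquad\text{for }q<k\text{ and }n\ge N_q .
\end{equation}

Take the spectral sequence of Lemma \ref{l:K}$(i)$ for $X=\Sigma^iD^j$ and $U=V=L_n$. The term $E^1_{p,q}$ is a sum of copies of $H_q(D^j_{n+i-p})$. We claim that for $p\in\{0,1\}$,
\begin{equation}\label{e:E2}
E^2_{p,k}=0\qquad\text{if }n>7(k+p)\text{ and }n+i\ge N_{k-1}+p+2 .
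\end{equation}
No differential $d^r$ with $r\ge2$ leaves this position. The one entering it comes from position $(p+r,k-r+1)$. That term is zero by \eqref{e:IH}, since
\[n+i-p-r\ge N_{k-1}-(r-2)\ge N_{k-r+1}.\]
So $E^2_{p,k}=E^\infty_{p,k}$, which vanishes by Corollary \ref{c:conn}. This proves \eqref{e:E2}.

Put $a=N_{k-1}+1$, and note that $a\ge7k$. Fix $m\ge7k+7$, and let $Q=G_m\times1\subseteq G_{m+a}$. We check the hypotheses of Lemma \ref{l:dual} for $M(m+a)$.

\emph{Invariants.} With $i=0$ and $p=0$, equation \eqref{e:E2} says that for $n>a$ the image of $M(n-1)$ generates $M(n)$ as a $G_n$-module. Hence $M(m+a)$ is generated by the image of $M(a)$, placed on the last $a$ handles. This image is fixed by $Q$.

\emph{Coinvariants.} Take $i=a$ and $n>m$. Then \eqref{e:E2} holds for both values of $p$, so $E^1_{2,k}\to E^1_{1,k}\to E^1_{0,k}\to0$ is exact. The group $G_n$ is transitive on $\Emb(L_p,L_n)$ with stabilizer $G_{n-p}$. Taking $G_n$-coinvariants therefore gives an exact sequence
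\[M(n-2+a)_{G_{n-2}}\To M(n-1+a)_{G_{n-1}}\To M(n+a)_{G_n}\To0 .\]
The first map is the difference of two face maps. On coinvariants each of them is the stabilization map, so the difference is zero and the second map is an isomorphism. Consequently
\[M(m+a)_Q\cong\colim_nM(n+a)_{G_n}.\]
The complex $(\Sigma^aD^j)_n=D^j_{n+a}$ consists of free $\Z[G_n]$-modules, and by \eqref{e:IH} it has no homology below degree $k$. So $M(n+a)_{G_n}=H_k\big(((\Sigma^aD^j)_n)_{G_n}\big)$. By Proposition \ref{p:stable}, $M(m+a)_Q=0$.

\emph{Finiteness.} Filter $D^j_{m+a}$ by $|S|$. This gives $M(m+a)$ a finite filtration by $G_{m+a}$-modules whose quotients are subquotients of finite sums of groups $H_q(\I_{m+a+s};\Z)$, with $q\le k$ and $s\ge0$. As $m+a\ge k+2$, Theorem \ref{t:Gai} shows that $M(m+a)$ is a finitely generated abelian group on which transvections act unipotently.

Lemma \ref{l:dual} now gives $M(m+a)=0$. So $M(n)=0$ for all $n\ge a+7k+7=N_k$.
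\end{proof}

\section{Rational coefficients}\label{s:rational}
In this section homology has coefficients in $\Q$. Let $\V_\lambda=\V_\lambda(g)$ be the irreducible algebraic representation of $G_g$ indexed by the partition $\lambda$. It is self-dual.

\subsection{All degrees}
We use three known results.
\begin{itemize}
\item[$(1)$] For $g\ge q+2$, the $G_g$-module $H_q(\I_g)$ is a finite sum of modules $\V_\lambda$. For $g\ge4q+4$, only $\lambda$ with $|\lambda|\le3q$ occur \cite{Gai}.
\item[$(2)$] The map $H_d(\G_g;\V_\lambda(g))\to H_d(\G_{g+1};\V_\lambda(g+1))$ is an isomorphism for $g\ge4d+4$ \cite[Theorem 1.1]{MPPRW}.
\item[$(3)$] For $g\ge3$ and $p\le g-2$, we have $H_p(G_g;\V_\lambda)=0$ when $\lambda\ne0$, and $H_p(G_g;\Q)\to H_p(G_{g+1};\Q)$ is an isomorphism \cite{Bor,Tsh}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:rational}$(i)$]
Let $g\ge4k+4$. It suffices to show that the image of $H_k(\I_g)$ generates $H_k(\I_{g+1})$. If it does not, then by $(1)$ there is a surjection $\pi:H_k(\I_{g+1})\to\V_\lambda(g+1)$, with $|\lambda|\le3k$, that vanishes on this image. Put $M_q(g)=H_q(\I_g)\otimes\V_\lambda(g)$, and consider the maps
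\[s_q:M_q(g)_{G_g}\To M_q(g+1)_{G_{g+1}}.\]
Together with the self-duality of $\V_\lambda(g+1)$, the map $\pi$ defines a nonzero functional on the target of $s_k$ that vanishes on its image. So $s_k$ is not onto.

On the other hand, there is a relative Hochschild--Serre spectral sequence
\[E^2_{p,q}=H_p\big(G_{g+1},G_g;M_q(g+1),M_q(g)\big)\Longrightarrow H_{p+q}(\G_{g+1},\G_g;\V_\lambda),\]
whose limit vanishes in degrees $\le k$ by $(2)$. By $(1)$ and $(3)$, for $q\le k$ and $p\le k+1$ we have
\[H_p(G_g;M_q(g))=H_p(G_g;\Q)\otimes M_q(g)_{G_g},\]
and likewise for $g+1$, compatibly with stabilization. So if $s_q$ is bijective, then $E^2_{p,q}=0$ for $p\le k+1$.

Suppose that $q\le k$ and that $s_{q'}$ is bijective for all $q'<q$. Then $E^2_{0,q}=E^\infty_{0,q}=0$, so $s_q$ is onto. If $q<k$, then also $E^2_{1,q}=E^\infty_{1,q}=0$, so $s_q$ is injective. By induction $s_k$ is onto, a contradiction.
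\end{proof}

\subsection{The second homology}
By the work of Hain \cite{Hain}, Kupers and Randal-Williams \cite{KRW}, and Minahan and Putman \cite{MP}, in the corrected range $g\ge12$ given in \cite{P2},
\begin{equation}\label{e:H2}
H_2(\I_g)\cong \V_{1^2}^{\oplus2}\oplus\V_{2,1^2}\oplus\V_{1^4}^{\oplus2}\oplus\V_{2^2,1^2}\oplus\V_{1^6}.
\end{equation}
Let $H=L_g\otimes\Q$. The Johnson homomorphism induces $\tau_*:H_2(\I_g)\to\Lambda^2(\Lambda^3H)$. We write the inner exterior product by juxtaposition and the outer one as $\cw$. Testing abelian cycles against $\tau_*$ is the method of \cite{Hain}; here we keep track of their genus. By Zariski density, $G_g$-submodules of algebraic representations are $\Sp(2g,\Q)$-submodules.

\begin{proof}[Proof of Theorem \ref{t:rational}$(ii)$]
By \cite{J2}, there is a genus one bounding pair map $\varphi\in\I_2$ with $\tau(\varphi)=a_1b_1a_2$. There is also a genus two bounding pair map $\psi\in\I_3$, whose curves are disjoint from the support of $\varphi$, with $\tau(\psi)=(a_1b_1+a_2b_2)a_3$. The commuting pairs $(\varphi\oplus1,1\oplus\varphi)$ and $(\psi,\varphi)$ give classes in $H_2(\I_4)$ with images
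\[z_1=a_1b_1a_2\cw a_3b_3a_4,\qquad z_2=(a_1b_1+a_2b_2)a_3\cw a_1b_1a_2 .\]
We show that the module generated by $z_1$ and $z_2$ contains all seven summands of \eqref{e:H2}. By comparing dimensions, the two classes then generate $H_2(\I_g)$.

Let $Z$ be the module generated by $z_1$. Let $H'$ and $H''$ be spanned by the handles $1,2,3$ and $4,5,6$, respectively. The vector $a_1b_1a_2$ generates $\Lambda^3H'$ under $\Sp(H')$, so $Z\supseteq\Lambda^3H'\cw\Lambda^3H''$. Let $\mathfrak a$ be the span of the $a_i$. A $\textup{GL}(\mathfrak a)$-highest weight vector in a tensor power of $\mathfrak a$ is also a symplectic highest weight vector. Let $c:\Lambda^3H\to H$ be the contraction, normalized by $c(a_1b_1a_2)=a_2$.
\begin{itemize}
\item The vector $a_1a_2a_3\cw a_4a_5a_6\in Z$ generates $\Lambda^2(\Lambda^3\mathfrak a)$ under $\textup{GL}(\mathfrak a)$. This gives $\V_{2^2,1^2}$ and $\V_{1^6}$.
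\item The map $u\cw v\mapsto u\otimes cv-v\otimes cu$ sends $a_1a_2a_3\cw a_4b_4a_5\in Z$ to $a_1a_2a_3\otimes a_5$, which generates $\Lambda^3\mathfrak a\otimes\mathfrak a$. This gives $\V_{2,1^2}$ and $\V_{1^4}$.
\item The map $u\cw v\mapsto cu\wedge cv$ sends $z_1$ to $a_2a_4$. This gives $\V_{1^2}$.
\end{itemize}
So $Z$ contains these five pairwise non-isomorphic modules. Next, consider the equivariant map
\[\mu:\Lambda^2(\Lambda^3H)\to\Lambda^4H,\qquad \mu(u\cw v)=\sum_i\Big(\frac{\partial u}{\partial a_i}\frac{\partial v}{\partial b_i}-\frac{\partial u}{\partial b_i}\frac{\partial v}{\partial a_i}\Big).\]
We have $\mu(z_1)=0$, so $\mu(Z)=0$, while $\mu(z_2)=3a_1b_1a_2a_3$. The module generated by $\mu(z_2)$ contains the nonzero primitive vector $(a_1b_1-a_4b_4)a_2a_3$, and it contracts onto a module containing $a_2a_3$. This gives second copies of $\V_{1^4}$ and $\V_{1^2}$, as required.

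To see that genus three is not enough, let $\theta_g:H_2(\I_g)\to\Lambda^6H$ be $\tau_*$ followed by multiplication. It is equivariant and compatible with stabilization. It is nonzero for $g\ge6$, since $a_1a_2a_3\cw a_4a_5a_6\in Z$. So it is enough to show that $\theta_3=0$.

For $g=3$ the target is the trivial module $\Q$. Morita \cite{Mor} extended $\tau$ to a crossed homomorphism $\G_g\to\Lambda^3H$. Up to a nonzero scalar, $\theta_3\in H^2(\I_3;\Q)$ is the restriction of the class in $H^2(\G_3;\Q)$ obtained by applying an invariant functional to the cup square of this extension. By Kawazumi and Morita \cite{KM}, every such class is a multiple of the first Miller--Morita--Mumford class. That class is rationally pulled back from the symplectic group, so it vanishes on $\I_3$.
\end{proof}

\end{document}
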